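\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\e}[1]{\,{\rm e}^{#1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caG}{\mathcal G}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caN}{\mathcal N}
\newcommand{\caQ}{\mathcal Q}
\newcommand{\caU}{\mathcal U}
\newcommand{\caV}{\mathcal V}
\newcommand{\caW}{\mathcal W}
\newcommand{\caZ}{\mathcal Z}
\newcommand{\frc}{\mathfrak c}
\newcommand{\frn}{\mathfrak n}
\newcommand{\sfB}{\mathsf B}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfK}{\mathsf K}
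\newcommand{\sfM}{\mathsf M}
\newcommand{\sfW}{\mathsf W}
\newcommand{\bfP}{\mathbf P}

\begin{document}

\title[Topological order in $Sp(N)$ antiferromagnets]{A proof of topological order in $Sp(N)$ Heisenberg antiferromagnets on the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbor $Sp(N)$ Heisenberg antiferromagnet on the triangular lattice, with $p$ Schwinger bosons per site. By means of a contour expansion around a liquid of dimers, we prove that it is a gapped $\bbZ_2$ spin liquid for all large $p$ and all $N\geq N_0(p)$. This establishes the existence of the phase predicted by Sachdev in 1992.
\end{abstract}

\maketitle

\section{Introduction}

A gapped spin liquid is a phase of a quantum magnet that breaks no symmetry, and whose ground states on a torus are nevertheless degenerate. Anderson proposed in 1973 that the Heisenberg antiferromagnet on the triangular lattice is a liquid of resonating valence bonds \cite{And}. With $SU(2)$ spins this model is now believed to order magnetically. Read and Sachdev strengthened the quantum fluctuations by enlarging $SU(2)=Sp(1)$ to $Sp(N)$, and their analysis \cite{RS91}, together with that of Wen \cite{Wen}, led to the notion of a $\bbZ_2$ spin liquid. Sachdev then predicted that the nearest-neighbor model on the triangular lattice is such a liquid when $N$ is large and the number $p$ of bosons per site is small compared with $N$ \cite{Sac}. The prediction rests on a saddle-point approximation, see also \cite{TMS}. As far as we know it has not been proved for any values of $N$ and $p$.

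In this paper we prove it for all large $p$ and $N\geq N_0(p)$. The Hamiltonian is
\begin{equation}\label{ham}
H_L=-\sum_{\langle xy\rangle}A_{xy}^\dagger A_{xy},
\end{equation}
where $A_{xy}^\dagger$ creates an $Sp(N)$ singlet on the edge $xy$. We show that on a large torus there are exactly four low-lying states, that they are separated from the rest of the spectrum by a uniform gap, and that no local observable can tell them apart.

Existing results on topological order mostly concern Hamiltonians designed to have a known ground state. The toric code \cite{Kit} and a dimer model on the kagome lattice \cite{MSP} are sums of commuting terms, and the stability of such models is well understood \cite{BHM,Kli,MZ}. The quantum dimer model \cite{RK} on the triangular lattice was found to have a liquid phase in \cite{MS}; for a recent treatment of its gap and topological order see \cite{Xu}. There are also rotation-invariant spin models with many-body interactions tailored to valence-bond states \cite{RMS,SPCP}. In another direction, the computer-assisted proof of the spin-one Haldane gap \cite{OAI} has been extended to two dimensions, and to the toric code in a field \cite{Gro}; that method needs Hermitian transfer matrices in the spatial directions. None of these results applies to \eqref{ham}, which is frustrated and has no explicit ground state.

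Our approach shares its large-$n$ dimer picture with the proof of dimerization in $SU(n)$ chains by Nachtergaele and Ueltschi \cite{NU}, which uses the loop representation of \cite{AN} (see \cite{ADW,BMNU} for later developments). Their idea is that a large loop weight forces a background of short loops, or dimers, and that departures from this background are contours that obey a Peierls bound. On the chain the background is one of two frozen patterns. Here it fluctuates, and the loop weights have signs, so we work with operators. In Section \ref{sec dimer} we isolate the dimers and rewrite them as a toric code coupled to oscillators. We construct the background in Section \ref{sec background}, and we estimate its contours in Section \ref{sec contour}. Some open questions are collected at the end.

Several other ingredients have antecedents. The formal reduction to a dimer model at large $N$ is in \cite{RS89,MSG}, and the mechanism that produces a $\bbZ_2$ gauge field is in \cite{FS,MSF}. Space-time expansions for relatively bounded perturbations of classical models are due to Kennedy and Tasaki \cite{KT} and Yarotsky \cite{Yar}; we follow their coarse-graining, but obtain the Peierls bound from exponential weights in the manner of \cite{CT}. Signs caused by linked contours also occur in \cite{MM,Rob}.

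\section{Setting \& results}

Let $L$ be even and $\Lambda_L=(\bbZ/L\bbZ)^2$. Put $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(1,1)$. The triangular lattice has an edge $(x,j)$, oriented from $x$ to $x+e_j$, for each $x\in\Lambda_L$ and $j=1,2,3$. Let $n=2N$. Each site carries boson operators $a_{x\alpha}$, $1\leq\alpha\leq n$, with number operator $N_x=\sum_\alpha a^\dagger_{x\alpha}a_{x\alpha}$. The Hilbert space
\[
\caH_L=\otimes_{x\in\Lambda_L}{\rm Sym}^p(\bbC^n)
\]
is the subspace where $N_x=p$ for all $x$. The Hamiltonian is \eqref{ham}, with one term for each edge and
\[
A_{xy}=\sum_{\alpha,\beta}\mathsf J_{\alpha\beta}\,a_{x\alpha}a_{y\beta},\qquad \mathsf J=\begin{pmatrix}0&1_N\\-1_N&0\end{pmatrix}.
\]
For $N=1$ we have $-A^\dagger_{xy}A_{xy}=2\vec S_x\cdot\vec S_y-p^2/2$, the usual antiferromagnet with spin $p/2$.

Let $E_1\leq E_2\leq\dots$ be the eigenvalues of $H_L$, repeated according to multiplicity.

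\begin{theorem}\label{thm gap}
There exist constants $p_0,c>0$ with the following property. For every $p\geq p_0$ there is $N_0(p)$ such that, for $N\geq N_0(p)$ and all even $L\geq L_0(p,N)$,
\[
E_4-E_1\leq\e{-cL},\qquad E_5-E_4\geq cp .
\]
\end{theorem}

The next theorem shows that this degeneracy is topological. Let $\bfP$ be the projection onto the four lowest states, and $\langle O\rangle=\frac14\Tr\bfP O$. We write $|O|$ for the smallest cardinality of a nonempty connected set of sites that supports the operator $O$.

\begin{theorem}\label{thm topo}
There exist constants $C,c>0$ such that, for $p,N,L$ as in Theorem \ref{thm gap} and all operators $O,O'$ of norm at most one,
\begin{itemize}
\item[(a)] $\|\bfP O\bfP-\langle O\rangle\bfP\|\leq C^{|O|}\e{-cL}$;
\item[(b)] $|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\leq C^{|O|+|O'|}\e{-c\dist({\rm supp}\,O,\,{\rm supp}\,O')}$.
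\end{itemize}
\end{theorem}

The state $\langle\cdot\rangle$ has all the symmetries of $H_L$. By (a), every infinite-volume limit of vectors in the range of $\bfP$ is therefore invariant under $Sp(N)$ and under the translations, rotations and reflections of the lattice. By (b) it has neither magnetic nor valence-bond order.

The ground states are also long-range entangled, by the argument of \cite{BHV}. Suppose that one of them is prepared from a product state by a nearest-neighbor circuit of depth $d\geq1$. It then spans the common range of $L^2$ commuting projections with $|O|\leq Cd^2$. Evaluating these in an orthogonal low-lying state and using (a) gives $1\leq 2L^2C^{Cd^2}\e{-cL}$, so $d$ is at least of order $\sqrt L$.

Both theorems are proved at the end of Section \ref{sec contour}. We use the following conventions. Distances are $\ell^\infty$ distances, $B(x,s)$ is the ball of radius $s$, and variables on the edge $(x,j)$ are located at $x$. A family of local operators is \emph{periodic} if it is covariant under $2\bbZ^2$ and does not depend on $L$ for $L$ large. The letters $c,C,r_0$ denote absolute constants that may change from line to line, and $C_p$ depends on $p$ only. Parameters are chosen large in the order $r,p,n,L$, where $r$ is introduced in Section \ref{sec background}.

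\section{Dimer representation}\label{sec dimer}

\subsection{Short loops and dimers}

We attach to each edge $b$ an auxiliary boson mode $c_b$, and set $m_b=c_b^\dagger c_b$ and $D_x=\sum_{b\ni x}m_b$. We call $N_x+D_x$ the \emph{charge} at $x$. Let $\caK$ be the space where all charges equal $p$. The operator $H_L$ acts on $\caK$ and commutes with every $m_b$, and $\caH_L$ is the sector $m=0$.

The $4$-cycles of the lattice are the rhombi $\Diamond$ spanned at a site $x$ by $e_i$ and $e_j$, $i<j$. We label the sides $1,2,3,4$ cyclically, with $1,3$ parallel to $e_i$. Let $\zeta_\Diamond$ equal $1$ on the sides $1,3$ and $-1$ on the sides $2,4$. With $\nu_b=m_b-p/6$, define
\begin{gather*}
t_\Diamond(m)=2\sqrt{(m_1+1)m_2(m_3+1)m_4},\qquad t'_\Diamond(m)=t_\Diamond(m-\zeta_\Diamond),\\
\caV_\Diamond=(m_1+m_3+1)(m_2+m_4+1)-t_\Diamond-t'_\Diamond,\qquad
\caV_x=\sum_{i\in\bbZ/6\bbZ}\bigl(\nu_i^2+\tfrac12\nu_i\nu_{i+3}\bigr).
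\end{gather*}
In $\caV_x$ the index runs cyclically over the edges at $x$. The arithmetic-geometric mean inequality and Taylor's formula give, for $0\leq m_b\leq p$,
\begin{equation}\label{pot}
\caV_x\geq\tfrac12\sum_i\nu_i^2,\qquad
0\leq\caV_\Diamond=\tfrac12(\nu_1-\nu_3)^2+\tfrac12(\nu_2-\nu_4)^2+O(1+|\nu|^3/p).
\end{equation}
The dimer Hamiltonian is the sum of nonnegative local terms defined by
\begin{multline*}
\langle f,H^{\rm dim}f\rangle=\sum_m\sum_\Diamond t_\Diamond(m)\|f(m+\zeta_\Diamond)-f(m)\|^2\\
+\sum_m\Bigl(\sum_x\caV_x+\sum_\Diamond\caV_\Diamond\Bigr)\|f(m)\|^2 .
\end{multline*}
Two non-parallel edges at a site belong to exactly one rhombus, so
\[
\sum_\Diamond(m_1+m_3)(m_2+m_4)=\tfrac12\sum_x\Bigl(D_x^2-\sum_im_i^2-\sum_im_im_{i+3}\Bigr).
\]
It follows that $H^{\rm dim}$ equals
\begin{equation}\label{qdm}
H^{\rm flip}=\sum_bm_b^2-2\sum_\Diamond\bigl(c_1^\dagger c_3^\dagger c_2c_4+{\rm h.c.}\bigr)
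\end{equation}
plus a sum over $x$ of quadratic polynomials in $D_x$.

\begin{proposition}\label{prop dimer}
For $n\geq n_0(p)$ there is a charge-preserving unitary $U$, which enlarges supports by at most $r_0$, such that on $\caK$
\[
UH_LU^\dagger={\rm const}+\frac n2\sum_xN_x+H^{\rm dim}+\sum_xw_x .
\]
The $w_x$ are periodic, self-adjoint, charge-preserving, and supported in $B(x,r_0)$. When all charges are at most $p$, we have
\begin{equation}\label{rem}
\pm w_x\leq1+C_p\sum_{y\in B(x,r_0)}N_y,\qquad Um_bU^\dagger\leq C_p\bigl(N_x+\tfrac1n\bigr)\quad(x\in b).
\end{equation}
\end{proposition}

\begin{proof}
Here $O(\cdot)$ refers to the norm on the space where all charges are at most $k$, for any fixed $k$. Let $d_b=n^{-1/2}A_{xy}$ if $b$ goes from $x$ to $y$. We have $[A_{xy},A^\dagger_{xy}]=n+N_x+N_y$, and $[A_{xy},A_{xu}^\dagger]=\sum_\alpha a_{u\alpha}^\dagger a_{y\alpha}$ for $u\neq y$. Hence
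\begin{equation}\label{ccr}
d_b=O(1),\qquad[d_b,d_{b'}]=0,\qquad[d_b,d_{b'}^\dagger]=\delta_{bb'}+O(1/n).
\end{equation}
This remains true if $b$ or $b'$ is a pair of non-adjacent sites.

Let $U_b(\theta)=\exp\theta(c_b^\dagger d_b-d_b^\dagger c_b)$. Differentiating in $\theta$ and using \eqref{ccr}, we see that up to $O(1/n)$ it rotates the pair $(d_b,c_b)$ and fixes all other modes. Split the edges into six periodic perfect matchings, and let $U$ be the product of the $U_b(\pi/2)$, one matching after the other. Then
\[
Ud_bU^\dagger=c_b+O(1/n),\qquad Uc_bU^\dagger=-d_b+O(1/n).
\]
This gives the second bound in \eqref{rem}. It also shows that $UH_LU^\dagger=-n\sum_bm_b+\sum_bW_b$, where $W_b=n(m_b-Ud_b^\dagger d_bU^\dagger)$ is local and $O(1)$. On $\caK$ the first sum is $\frac n2\sum_xN_x$ plus a constant.

Let $W_b^0$ be the partial expectation of $W_b$ in the vacuum of the $a$'s. We compute $\sum_bW_b^0$ on one fixed large torus. For $m$ with all $D_x\leq p$, let $\phi_m=\prod_b(m_b!)^{-1/2}(d_b^\dagger)^{m_b}|0\rangle$. Regard Fock vectors as polynomials in variables $z_x\in\bbC^n$, so that $A_{xy}^\dagger$ multiplies by $z_{xy}=z_x\cdot\mathsf Jz_y=-z_{yx}$. The operator $A_{xy}$ obeys the rules of the loop representation. If both derivatives fall on one factor $z_{xy}$, a short loop closes and the factor is replaced by $n$. If they fall on two factors $z_{xu}$ and $z_{yv}$, these are replaced by $z_{uv}$. The terms of $A^\dagger_{xy}A_{xy}\phi_m$ are thus of four kinds.
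\begin{itemize}
\item Short loops, and terms with $u=y$ or $v=x$, add up to $\phi_m$ times $m_b(n+D_x+D_y-m_b-1)$.
\item Terms with $u=v$ vanish.
\item If $u,v$ are otherwise adjacent, the term flips the rhombus $xyvu$. Its sign is positive because parallel edges have the same orientation. Each flip arises from two edges.
\item The remaining terms contain a non-adjacent pair. By \eqref{ccr} they are $O(1)$, and their overlap with any $\phi_{m'}$ is $O(1/n)$.
\end{itemize}
Let $m,m'$ have the same $D_x$, and put $H_*=H_L+n\sum_bm_b$, where the sum is evaluated at $m$. We have $H_*=O(n)$, both $H_*\phi_m$ and $H_*\phi_{m'}$ are $O(1)$, and $U^\dagger|m\rangle=\phi_m+O(1/n)$. Therefore
\begin{align*}
\langle m'|\textstyle\sum_bW_b^0|m\rangle&=\langle\phi_{m'},H_*\phi_m\rangle+O(1/n)\\
&=\langle m'|H^{\rm flip}-\textstyle\sum_x(D_x^2-\frac12D_x)|m\rangle+O(1/n).
\end{align*}

Expand both operators in normal-ordered monomials $(c^\dagger)^{m'}c^{m}$ with $D_x\leq p$. The coefficients are determined from the matrix elements by a triangular system, so they differ by $O(1/n)$. Only monomials of bounded diameter occur, and by locality their coefficients are the same on every larger torus.

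Now let $w_x$ collect the operators $W_b-W_b^0$ for $b=(x,j)$, a periodic self-adjoint share of these $O(1/n)$ monomials, and the leftover polynomial in $D_x=p-N_x$ minus its value at $N_x=0$. Let $\Pi$ be the projection onto $N_y=0$ for all $y\in B(x,r_0)$. Then $\|w_x\|\leq C_p$ and $\|\Pi w_x\Pi\|\leq C_p/n$. The Cauchy--Schwarz inequality gives $\pm w_x\leq1+C_p(1-\Pi)$.
\end{proof}

\subsection{Solving the constraint}

We use the letter $e$ for the edges $(x,1),(x,2)$, which form a square lattice. Define
\begin{equation}\label{defu}
u_{x,1}=m_{x,1}-m_{x,3},\qquad u_{x,2}=m_{x,2}+m_{x-e_1,3}-\lfloor p/3\rfloor .
\end{equation}
The condition that the charge at $x$ equals $p$ becomes
\begin{equation}\label{gauss}
2m_{x,3}=p-2\lfloor p/3\rfloor-N_x-\sum_{e\ni x}u_e .
\end{equation}
So $(u,N)$ determines $m$. Up to bounded additive constants, $\nu$ is a local linear function of $(u,N)$, and $u$ is a local linear function of $\nu$. Let $\square_x$ be the vector $\zeta_\Diamond$ of the rhombus spanned at $x$ by $e_1,e_2$. In the variables $u$, the three flips at $x$ are translations by
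\begin{equation}\label{flips}
\square_x,\qquad\square_{x+e_1}+2\cdot1_{(x,1)},\qquad\square_x+2\cdot1_{(x,2)} .
\end{equation}
We keep the notation $\zeta_\Diamond$ for these vectors.

We now embed $\caK$ in a tensor product. Let each $u_e$ range freely over $\{-4p,\dots,4p+1\}\simeq\bbZ_{8p+2}$, and let each site carry the Fock space with $N_x\leq p$. Define $m_b\in\frac12\bbZ$ by \eqref{defu} and \eqref{gauss}. We call $b$ \emph{good} if $m_b\in\{0,1,\dots,p\}$, and \emph{bad} otherwise. Then $\caK$ is the subspace where all edges are good.

A local charge-preserving operator $O$ has an extension $\hat O$, which acts as $O$ when all edges within distance $3$ of its support are good, and as $0$ otherwise. The extension is local, its norm is not larger, and it commutes with every indicator $1_{b\text{ bad}}$. Extending $H^{\rm dim}$ term by term, we set
\[
\hat H^0=\frac1p\hat H^{\rm dim}+p\sum_b1_{b\text{ bad}},\qquad
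\hat H=\hat H^0+\frac n{2p}\sum_xN_x+\frac1p\sum_x\hat w_x .
\]
On $\caK$, the operator $p\hat H$ equals $UH_LU^\dagger$ up to a constant.

\subsection{Qubits and oscillators}

Let $S_e$ be the cyclic shift $u_e\mapsto u_e+1$. Since $4$ does not divide $8p+2$, the numbers $\pm\ii$ are not eigenvalues of $S_e$. The involutions
\[
\sigma^1_e=(-1)^{u_e},\qquad\sigma^3_e={\rm sign}(S_e+S_e^\dagger)
\]
anticommute. They identify $\ell^2(\bbZ_{8p+2})$ with $\bbC^2\otimes\caW$, where $\caW=\{\sigma^3=1\}$. On the qubits we have the toric code operators
\[
\Sigma^1_x=(-1)^p\prod_{e\ni x}\sigma_e^1,\qquad\Sigma^3_x=\prod_{e\in{\rm supp}\,\square_x}\sigma_e^3 .
\]
They commute, and each family has product $1$. The \emph{code space}, where they all equal $1$, has dimension four \cite{Kit}.

Let $\eta_0,\eta_1,\dots$ be the Hermite functions, scaled so that $\eta_0(\xi)\propto\e{-\kappa\xi^2/2}$. The absolute constant $\kappa$ is fixed in Section \ref{sec background}. By Poisson summation, any fixed number of the vectors $p^{-1/4}\eta_k(u/\sqrt p)$ are orthonormal and belong to $\caW$, up to errors $O(p^{-\infty})$. Projection onto $\caW$ and the Gram--Schmidt procedure turn them into orthonormal vectors $\eta_k^p\in\caW$. Let $\Pi^0_e$ be the projection of $\caW$ onto $\eta_0^p$, and
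\begin{gather*}
R_e=p^{-1}u_e^2+p|S_e^2-1|^2,\qquad\bar R_e=\tfrac12(R_e+\sigma_e^3R_e\sigma_e^3),\\
g_e=(1-\Pi_e^0)(1+\bar R_e)(1-\Pi^0_e).
\end{gather*}
The operator $\bar R_e$ commutes with $\sigma_e^1$ and $\sigma_e^3$, so it acts on $\caW$ only. Our reference Hamiltonian is the sum of the commuting operators
\[
g_x=g_{(x,1)}+g_{(x,2)}+p(2-\Sigma_x^1-\Sigma_x^3)+\frac npN_x .
\]
Their spectra lie in $\{0\}\cup[1,\infty)$. We write $G(D)=\sum_{x\in D}g_x$ and $G=G(\Lambda_L)$.

\begin{lemma}\label{lem compare}
We have $\hat H=\sum_x\hat h_x$ with periodic terms supported in $B(x,r_0)$, and
\[
\pm\hat h_x\leq C\bigl(1+G(B(x,r_0))\bigr),\qquad p\,1_{(x,j)\text{ \rm bad}}\leq C\bigl(1+G(B(x,r_0))\bigr).
\]
In the sector where all $N_x$ vanish, $\hat H^0\geq cG-CL^2$.
\end{lemma}

\begin{proof}
Let $Z=\exp(2\pi\ii u_e/(8p+2))$, so that $u_e^2/p$ is comparable to $p|Z-1|^2$. The operator $Z$ moves the eigenvalues of $S_e$ by one step. Hence $[Z,\sigma^3_e]$ vanishes except on eigenvectors whose eigenvalue is next to $\pm\ii$, and $\|[Z,\sigma_e^3]f\|\leq2\|(S_e^2-1)f\|$. This gives $\frac12R_e\leq\bar R_e\leq CR_e$. Since $\langle\eta_0^p,\bar R_e\eta_0^p\rangle\leq C$, the forms $1+g_e$ and $1+R_e$ are comparable.

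Let $S^\zeta$ denote translation by $\zeta$. From $|S_e-\sigma_e^3|\leq|S_e^2-1|$ we get $|S^{\square_x}-\Sigma_x^3|\leq\sum_{e\in{\rm supp}\,\square_x}|S^2_e-1|$. Consider the two commuting families
\begin{equation}\label{families}
\{|S^{\zeta_\Diamond}-1|^2\}\qquad\text{and}\qquad\{|S_e^2-1|^2,\ 1-\Sigma_x^3\}.
\end{equation}
By \eqref{flips}, each member of one family is bounded by $C$ times a sum of nearby members of the other.

If $b$ is bad, then by \eqref{defu} and \eqref{gauss} we have $\Sigma_y^1=-1$, or $N_y\geq1$, or $|u_e|\geq cp$, somewhere near $b$. For $n\geq p^2$ this proves the bound on $1_{b\text{ bad}}$. The bound on $\hat h_x$ then follows from $t_\Diamond\leq Cp^2$, \eqref{pot}, \eqref{rem} and \eqref{families}.

Suppose now that all $N_x$ vanish. If $\Sigma_x^1=-1$, then $(x,3)$ is bad. The quantity $u_e^2$ is controlled by \eqref{pot} if all nearby edges are good, and by the penalty otherwise. Thus
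\begin{equation}\label{diag}
\sum_ep^{-1}u_e^2+p\sum_x(1-\Sigma^1_x)\leq C(\hat H^0+L^2).
\end{equation}
By \eqref{families} it remains to bound the sum of $p|f(u+\zeta_\Diamond)-f(u)|^2$ over $u$ and $\Diamond$. If $\Sigma_y^1=1$ and $|u_e|\leq cp$ near $\Diamond$, then $t_\Diamond\geq cp^2$ and the term is controlled by $\hat H^0$. Otherwise the summands of \eqref{diag} near $\Diamond$ add up to at least $cp$, both at $u$ and at $u+\zeta_\Diamond$, and we use $|a-b|^2\leq2|a|^2+2|b|^2$.
\end{proof}

\section{The background state}\label{sec background}

Let $r$ be a large integer, $\rho=r^4$, and $\ell=8\rho^8$. We compare $\hat H$ with $G$ on the single torus $\Lambda_\ell$, whose size does not depend on $p$ or $n$.

\subsection{Harmonic approximation}

Let $\xi_e$ be real variables and $\pi_e=-\ii\partial/\partial\xi_e$. Let $\nu(\xi)$ be the linear part of the map $u\mapsto\nu$ at $N=0$. With this substitution, define
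\[
H^{\rm osc}=\tfrac1{18}\sum_\Diamond(\zeta_\Diamond\cdot\pi)^2+\sum_x\caV_x+\tfrac12\sum_\Diamond\bigl[(\nu_1-\nu_3)^2+(\nu_2-\nu_4)^2\bigr]=\pi\cdot\sfM\pi+\xi\cdot\sfK\xi .
\]
The matrices $\sfM,\sfK$ are translation invariant and have finite range. We have $\sfK\geq c$ by \eqref{pot} and \eqref{defu}. We also have $\sfM\geq c$, because $2\cdot1_e$ is a difference of two vectors in \eqref{flips}. This is where the frustration of the lattice produces a gap.

Let $\sfW=\sfM^{-1/2}(\sfM^{1/2}\sfK\sfM^{1/2})^{1/2}\sfM^{-1/2}$ and $E=\Tr\sfM\sfW$. Then $\sfW\sfM\sfW=\sfK$, so
\begin{equation}\label{square}
H^{\rm osc}-E=(\pi-\ii\sfW\xi)^\dagger\cdot\sfM(\pi-\ii\sfW\xi).
\end{equation}
The Fourier symbol of $\sfW$ is real-analytic and positive definite. We take $\kappa$ to be twice its maximal norm, and set
\[
\sfC=\kappa^{-1}(\kappa\sfW^{-1}-1)^{1/2},\qquad\sfB=\kappa\sfC\sfW .
\]
These real symmetric matrices have analytic symbols, so their kernels on $\bbZ^2$ decay exponentially. Let $\sfB_r,\sfC_r$ be their truncations to range $r$.

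Let $\frn_e$ be the number operator of the basis $(\eta_k)$, and put $\caN=\sum_e\frn_e$ and $\Omega=\otimes_e\eta_0$. Let $\bar\xi_e,\bar\pi_e$ be the compressions of $\xi_e,\pi_e$ to $\{\frn_e\leq r\}$, extended by zero. Define
\begin{equation}\label{defU}
\caU=\exp\bigl(\tfrac\ii2\bar\xi\cdot\sfB_r\bar\xi\bigr)\exp\bigl(\tfrac\ii2\bar\pi\cdot\sfC_r\bar\pi\bigr).
\end{equation}
Each exponent is a sum of commuting terms, so $\caU$ enlarges supports by at most $2r$.

\begin{lemma}\label{lem gauss}
On $\Lambda_\ell$, for $r$ large,
\[
\langle\caU\Omega,(H^{\rm osc}-E)\caU\Omega\rangle\leq\e{-cr},\qquad H^{\rm osc}-E\geq cr^{-3}\,\caU\caN\caU^\dagger-\e{-cr}.
\]
\end{lemma}

\begin{proof}
Powers of $\ell$ will be absorbed in $\e{-cr}$. Let $\caG$ be given by \eqref{defU} without the bars. Then
\[
\caG^\dagger(\pi-\ii\sfW\xi)\caG=\pi+(\sfB_r-\ii\sfW)(\xi-\sfC_r\pi).
\]
With $\sfB,\sfC$ in place of $\sfB_r,\sfC_r$, the right side equals $(1-\ii\kappa\sfC)^{-1}(\pi-\ii\kappa\xi)$. The truncation changes the matrices by $C\e{-cr}$ in norm, so \eqref{square} gives
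\begin{equation}\label{exactG}
\langle\caG\Omega,(H^{\rm osc}-E)\caG\Omega\rangle\leq\e{-cr},\qquad H^{\rm osc}-E\geq c\,\caG\caN\caG^\dagger-\e{-cr}.
\end{equation}

Next we estimate $\psi=\caU\Omega-\caG\Omega$. Apply to each of the two factors the Duhamel bound
\[
\|(\e{\ii\bar X}-\e{\ii X})f\|\leq\sup_{0\leq s\leq1}\|(\bar X-X)\e{\ii sX}f\|.
\]
The vectors $\e{\ii sX}f$ that occur are centered Gaussian states with bounded covariances. In such states $\e{c\frn_e}$ has bounded expectation. The term of $\bar X-X$ on the pair $e,e'$ vanishes when $\frn_e+\frn_{e'}\leq r-2$, and it is bounded relative to $1+\frn_e+\frn_{e'}$. Hence $\|\psi\|\leq\e{-cr}$. Since $\|\caN\psi\|\leq Cr\ell^2$, we also have $\langle\psi,\caN\psi\rangle\leq\e{-cr}$. Together with \eqref{exactG} this proves the first claim.

The operator $\frn_e1_{\frn_e>r}$ commutes with $\caU$, so $\caU\frn_e\caU^\dagger\leq r+\frn_e$. Let $O_e=\caG^\dagger\caU\frn_e\caU^\dagger\caG\geq0$. It is supported within distance $4r$ of $e$, and $O_e\leq Cr(1+\caN_e)$, where $\caN_e$ is the number operator of that region. Moreover $\langle\Omega,O_e\Omega\rangle=\langle\psi,\caU\frn_e\caU^\dagger\psi\rangle\leq\e{-cr}$. Splitting a vector into its parts with $\caN_e=0$ and $\caN_e\geq1$, we get $O_e\leq2\e{-cr}+Cr\caN_e$. Summing over $e$ gives $\caU\caN\caU^\dagger\leq Cr^3\caG\caN\caG^\dagger+\e{-cr}$, and the second claim follows from \eqref{exactG}.
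\end{proof}

\subsection{Comparison on a fixed torus}

We let $\caU$ act on $\otimes_e\caW$, on any torus, by identifying $\eta_k$ with $\eta_k^p$ for $k\leq r$. Let $P$ be the projection onto $\ker G$. It has rank four.

\begin{proposition}\label{prop background}
Let $r$ be large, $p\geq p_0(r)$ and $n\geq n_0(r,p)$. Then
\begin{equation}\label{Ug}
\caU^{\pm1}g_x\,\caU^{\mp1}\leq C(r+g_x).
\end{equation}
We have $H':=\caU^\dagger\hat H\caU=\sum_xh_x$, with periodic terms supported in $B(x,\rho)$ that satisfy
\begin{equation}\label{H1}
\pm h_x\leq\rho\bigl(1+G(B(x,\rho))\bigr).
\end{equation}
On the torus $\Lambda_\ell$,
\begin{equation}\label{H2}
H'-E\geq\rho^{-1}G-\rho^{-80},\qquad P(H'-E)P\leq\rho^{-80}P .
\end{equation}
\end{proposition}

\begin{proof}
If $F$ is a finite linear combination of products of Hermite functions, let $F^p$ be obtained by replacing each $\eta_k$ by $\eta_k^p$. By Taylor's formula, $g_eF^p-(g_e^\infty F)^p\to0$ as $p\to\infty$, where $g_e^\infty$ is the compression of $1+\xi_e^2+4\pi_e^2$ to $\{\frn_e\geq1\}$. Note that $g_e^\infty\leq C\frn_e$.

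Let $\Pi$ be the projection onto the span of $\eta_0^p,\dots,\eta_r^p$. For large $p$ we have $\Pi g_e\Pi\leq Cr$. The operator $g'=(1-\Pi)g_e(1-\Pi)$ commutes with $\caU$, and it satisfies $g_e\leq2g'+Cr$ and $g'\leq2g_e+Cr$. This proves \eqref{Ug}, and \eqref{H1} follows from Lemma \ref{lem compare}.

We turn to \eqref{H2}. By \eqref{rem}, $\hat H\geq\hat H^0+\frac n{4p}\sum_xN_x-\ell^2/p$. The right side commutes with all $N_x$. In the sectors where some $N_x\neq0$, it exceeds $E+\rho^{-1}\caU G\caU^\dagger$ once $n$ is large. We may therefore restrict to the sector $N=0$. There $\hat H^0$ and $G$ do not depend on $n$, and the compression of $\hat H-\hat H^0$ has norm at most $\ell^2/p$.

Let $\chi$ be in the code space. As a function of the parities of the $u_e$, it vanishes unless all $\Sigma_x^1=1$, and it is invariant under the flips \eqref{flips}. Up to $O(p^{-\infty})$, the vector $\chi\otimes F^p$ is a constant multiple of $\chi(u\bmod2)F(u/\sqrt p)$, and it is supported where all $|u_e|\leq p^{0.6}$. In that region all edges are good, $t_\Diamond=\frac{p^2}{18}(1+o(1))$, and $t_\Diamond-t'_\Diamond=O(p)$. Taylor's formula and \eqref{pot} give
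\begin{equation}\label{conv}
\hat H^0(\chi\otimes F^p)-\chi\otimes(H^{\rm osc}F)^p\to0 .
\end{equation}
With $F=\caU\Omega$, Lemma \ref{lem gauss} now yields the second bound in \eqref{H2}.

For the first bound, let $\lambda_p$ be the lowest eigenvalue of $\caQ_p=\hat H^0-\rho^{-1}\caU G\caU^\dagger$, and $f_p$ a normalized eigenvector. By Lemma \ref{lem gauss},
\[
\caQ:=H^{\rm osc}-\rho^{-1}\sum_e\caU g_e^\infty\caU^\dagger\geq E-\e{-cr}.
\]
It suffices to prove the same lower bound for $\lambda=\liminf\lambda_p$. We pass to a subsequence that realizes $\lambda$ and along which the parity of $p$ is fixed.

Lemma \ref{lem compare} and \eqref{Ug} give $\caQ_p\geq cG-C\ell^2$, and $\lambda_p$ is bounded above by \eqref{conv}. Hence $\langle f_p,Gf_p\rangle$ is bounded. The part of $f_p$ outside the code space then tends to zero. Write the remaining part as $\sum_{i=1}^4\chi_i\otimes f_{p,i}$ with orthonormal $\chi_i$, and regard $f_{p,i}$ as a step function of $\xi=u/\sqrt p$, with the same norm. Since $|S_e-1|\leq|S_e^2-1|$ on $\caW$, these functions have bounded second moments, and their difference quotients are bounded in $L^2$.

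By the Kolmogorov--Riesz theorem, a subsequence converges in $L^2$ to limits $f_i$. They are not all zero, and they belong to the form domain of $\caN$. Testing $\caQ_pf_p=\lambda_pf_p$ against $\chi_i\otimes F^p$ gives $\langle\caQ F,f_i\rangle=\lambda\langle F,f_i\rangle$. The functions $F$ are dense in that form domain, on which the form of $\caQ$ is continuous. Thus $\lambda\geq E-\e{-cr}$.
\end{proof}

\section{Contour representation}\label{sec contour}

Let $q_x$ be the projection onto $(\ker g_x)^\perp$. We say that $x$ is \emph{excited} if $q_x=1$, and we put $P_D=\prod_{x\in D}(1-q_x)$. Each site carries two qubits and an auxiliary space, made of two copies of $\caW$ and the Fock space. The site is unexcited precisely when $\Sigma^1_x=\Sigma_x^3=1$ and the auxiliary space is in its vacuum $\eta_0^p\otimes\eta_0^p\otimes|0\rangle$.

We use a standard property of the toric code \cite{Kit,BHM}. Suppose that a product of Pauli matrices is supported in a rectangle with sides less than $L/2$, and that it commutes with all $\Sigma^1_x,\Sigma^3_x$. Then, up to a phase, it is a product of those $\Sigma^1_x,\Sigma_x^3$ with $x$ within distance $2$ of the rectangle. Consequently, if $O$ is supported in $B(x,s)$ with $s\leq10\rho$, then
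\begin{equation}\label{ltqo}
P_{B(x,s+2)}\,O\,P_{B(x,s+2)}=\omega_0(O)P_{B(x,s+2)},
\end{equation}
where the number $\omega_0(O)$ does not depend on $L$.

\subsection{The cost of excitations}

We first pass from $\Lambda_\ell$ to arbitrary tori. Let $B_x=B(x,6\rho)$.

\begin{lemma}\label{lem split}
For $\rho$ large and all even $L\geq\ell$, we have $H'={\rm const}+K+V$, with $K=\sum_xk_x$ and $V=\sum_xv_x$. The terms are periodic, self-adjoint, and supported in $B(x,6\rho-2)$. They satisfy
\begin{itemize}
\item[(a)] $\pm v_x\leq\rho^{-30}(1+G(B_x))$ and $P_{B_x}v_xP_{B_x}=0$;
\item[(b)] $\pm k_x\leq C\rho^3G(B_x)$;
\item[(c)] $K\geq G/4\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta_y$ be the projection onto the event that $y$ is the first excited site of $B(y,3\rho)$ in lexicographic order. Define
\begin{gather*}
\tilde v_y=\sum_{x\in B(y,\rho+1)}\Theta_yh_xP_{B(y,4\rho)},\qquad v_y=\tilde v_y+\tilde v_y^\dagger,\\
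k_x=h_x-\omega_0(h_x)-\sum_{y\in B(x,\rho+1)}\bigl(\Theta_yh_xP_{B(y,4\rho)}+{\rm h.c.}\bigr).
\end{gather*}

(a) On $\Lambda_\ell$, the operator $H'-E+\rho^{-80}$ lies between $0$ and $C\rho^{17}(1+G)$, and its compression by $P$ is at most $2\rho^{-80}$. By the Cauchy--Schwarz inequality,
\[
\|(1+G)^{-1/2}(H'-E)P\|\leq C\rho^{-31}.
\]
By \eqref{ltqo}, $\tilde v_y^\dagger(1+G(B(y,3\rho)))^{-1}\tilde v_y$ is a multiple of $P_{B(y,4\rho)}$, and the multiple can be computed on $\Lambda_\ell$. There $\tilde v_yP=\Theta_y(H'-E)P$, and the range of this operator is unexcited outside $B(y,3\rho)$. The multiple is therefore at most $C\rho^{-62}$, which gives the bound. The identity follows from $P_{B_y}\Theta_y=0$.

(b) In the range of $h_xP_{B_x}$, the only sites of $B_x$ that can be excited lie in $B(x,\rho+1)$. Decompose according to the first of them, using \eqref{ltqo} if there is none. This shows that $k_xP_{B_x}=0$. All the projections commute with $G(B_x)$, so \eqref{H1} gives $\pm k_x\leq C\rho^3(1+G(B_x))$. Finally, $1\leq G(B_x)$ on the range of $1-P_{B_x}$.

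(c) On $\Lambda_\ell$ the constant in the lemma is at most $E+\rho^{-80}$, because $P(K+V)P=0$. Then \eqref{H2} and (a) give
\[
K\geq\rho^{-1}G-2\rho^{-80}-\rho^{-30}(\ell^2+C\rho^2G).
\]
Since $KP=0$ and $G\geq1-P$, we obtain $K\geq G/2\rho$ on $\Lambda_\ell$.

Let $\Delta$ be a square of side $\ell/4$ and $\Delta'$ its $8\rho$-neighborhood. Let $\partial\Delta$ be the set of sites of $\Delta'$ within distance $6\rho$ of the complement of $\Delta$. We claim that, for a suitable absolute constant $C_1$,
\begin{equation}\label{box}
\caD_\Delta:=\sum_{x\in\Delta}k_x+C_1\rho^5G(\partial\Delta)-\frac1{2\rho}G(\Delta')\geq0 .
\end{equation}
This operator is local, so its lowest eigenvalue $\lambda$ can be computed on $\Lambda_\ell$. It commutes with $\prod_{x\in\Delta'}\Sigma^1_x$ and $\prod_{x\in\Delta'}\Sigma_x^3$, which are supported along the boundary of $\Delta'$. Choose values of these two signs that occur in its lowest eigenspace.

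Now take two copies $\Delta_1,\Delta_2$ of $\Delta$, differing by the translation $(\ell/2,0)$. The operators attached to the two copies have disjoint supports. Hence there is a unit vector $f$ with $\caD_{\Delta_1}f=\caD_{\Delta_2}f=\lambda f$ and with the chosen signs in both copies. Outside $\Delta'_1\cup\Delta_2'$, we can take the auxiliary spaces in their vacuum and take $f$ to be an eigenvector of all $\Sigma_y^1,\Sigma_y^3$. Because the two copies carry equal signs, an even number of operators of each type equal $-1$ there. We remove these violations in pairs, by Pauli strings that run outside $\Delta_1'\cup\Delta'_2$ and commute with both $\caD_{\Delta_i}$. Now $f$ is unexcited outside $\Delta'_1\cup\Delta'_2$. By (b), the terms $k_x$ with $x\notin\Delta_1\cup\Delta_2$ are dominated in this state by the boundary terms of \eqref{box}. Thus $2\lambda\geq\langle f,(K-G/2\rho)f\rangle\geq0$, as claimed.

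Finally, sum \eqref{box} over all translates of $\Delta$ by $2\bbZ^2$ in $\Lambda_L$. Each site lies in $\ell^2/64$ of the squares, and in at most $C\rho\ell$ of the sets $\partial\Delta$. Hence $K\geq(\frac1{2\rho}-C\rho^6/\ell)G\geq G/4\rho$.
\end{proof}

\subsection{The Peierls bound}

Divide the torus by a rectangular grid into \emph{cells}, with sides between $20\rho$ and $40\rho$. Group the cells by a coarser grid into $L'\times L'$ \emph{blocks}, with between $\rho^8$ and $2\rho^8$ cells per side. Cells or blocks that touch, even at a corner, are adjacent. Let $\tau=\rho^2$. For sets of blocks $S$ and $I$, put $P^S=P_{\Lambda_L\setminus S}$ and
\[
T(I)=\sum_{S\subset I}(-1)^{|I\setminus S|}\e{-\tau P^S(K+V)P^S}P^S .
\]
By M\"obius inversion, $\e{-\tau(K+V)}=\sum_IT(I)$. One may think of $T(I)$ as the sum over all histories that excite exactly the blocks of $I$. Note that $T(\emptyset)=P$.

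In $P^S(K+V)P^S$, the terms with $B_x\cap S=\emptyset$ vanish. The others can be replaced by $P_{B_x\setminus S}(k_x+v_x)P_{B_x\setminus S}$, which commutes with $P^S$ and depends on only one connected component of $S$. It follows that
\begin{equation}\label{product}
T(I)=P^I\prod_{\frc}T_\frc .
\end{equation}
The product runs over the components of $I$. The operator $T_\frc$ depends only on $\frc$, is supported within distance $13\rho$ of $\frc$, and commutes with $q_y$ for $y\notin\frc$.

An excitation that visits a block must survive for a long time, or travel a long way, or be created or destroyed by $V$. The next lemma shows that these costs can be collected for many blocks at once.

\begin{lemma}\label{lem Peierls}
For $\rho$ large, $\|T(I)\|\leq\varepsilon^{|I|}$ with $\varepsilon=2{\rm e}\,\rho^{-1/49}$.
\end{lemma}

\begin{proof}
Choose $I'\subset I$ with $|I'|\geq|I|/49$ whose blocks are at mutual distance at least $4$, in units of blocks. Fix $S_0\subset I\setminus I'$ and a unit vector $\psi$. For $J\subset I'$ let
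\[
\psi_J(t)=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\e{-tP^{S_0\cup J'}(K+V)P^{S_0\cup J'}}P^{S_0\cup J'}\psi .
\]
Then $T(I)\psi$ is a signed sum of the vectors $\psi_{I'}(\tau)$ over at most $2^{|I|}$ sets $S_0$. It is enough to prove that $\|\psi_{I'}(\tau)\|\leq\e{|I|}\rho^{-|I'|}$.

For a set $X$ of cells in $S_0\cup I'$, let $Q_X$ be the projection onto the event that the cells containing excited sites are exactly those of $X$. Let $[X]$ be the set of blocks of $I'$ that meet $X$. The vector $\psi_{J,X}=Q_X\psi_J$ vanishes unless $[X]\subset J$, and we only consider such pairs. M\"obius inversion gives $\psi_{J,X}(0)=1_{J=[X]}Q_X\psi$ and
\begin{equation}\label{evol}
\frac{\rm d}{{\rm d}t}\psi_{J,X}=-\sum_{(J',X'):\,J'\cup[X]=J}Q_X(K+V)\psi_{J',X'} .
\end{equation}

For $j\in I'$ let $\alpha_j(X)=\max\{0,1-\rho^{-8}\dist(j,X)\}$, with the distance in units of cells and $\alpha_j(\emptyset)=0$. We introduce the weight $\theta=\rho^{8F-7|J|}$, where
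\[
F(J,X,t)=\sum_{j\in I'\setminus J}\min\{\alpha_j(X),t/\tau\}+\sum_{j\in J}\max\{1-\alpha_j(X),t/\tau\}.
\]
Set $\Psi_{J,X}=\theta\psi_{J,X}$ and
\[
y(t)=\sum_{J,X}\|\Psi_{J,X}\|^2,\qquad\caE(t)=\sum_{J,X}\langle\Psi_{J,X},G\Psi_{J,X}\rangle .
\]
Since $F([X],X,0)=0$ and $F(I',X,\tau)=|I'|$, we have $y(0)\leq1$ and $y(\tau)\geq\rho^{2|I'|}\|\psi_{I'}(\tau)\|^2$. We now estimate the contributions to $\frac12y'(t)$, for almost every $t$.

\emph{The time derivative of $\theta$.} Only blocks with $\alpha_j>0$ contribute. Each has its own excited cell nearby, so there are at most $|X|$ of them. Since $G\geq|X|$ on the range of $Q_X$, the contribution is at most $8\rho^{-2}(\log\rho)\caE$.

\emph{The terms $k_x$.} The ball $B_x$ meets at most four cells, which are mutually adjacent. If $Q_Xk_xQ_{X'}\neq0$, then $X$ and $X'$ agree outside these cells, and both contain one of them because $k_xP_{B_x}=0$. So at most one $\alpha_j$ changes, and by at most $\rho^{-8}$. Write $\theta'$ for the weight of $(J',X')$. If $J=J'$, then $|\theta/\theta'-1|\leq\rho^{-7}$. Otherwise $J=J'\cup\{j\}$ with $\alpha_j(X)=1$ and $\alpha_j(X')\geq1-\rho^{-8}$. Then $F$ increases by at most $\rho^{-8}$, and $\theta/\theta'\leq2\rho^{-7}$.

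If we replace $\theta/\theta'$ by $1_{J=J'}$, these terms give $-\sum_J\langle\Psi_J,K\Psi_J\rangle$ with $\Psi_J=\sum_X\Psi_{J,X}$. By Lemma \ref{lem split}(c) this is at most $-\caE/4\rho$. For fixed $x$, each pair $(J,X)$ is coupled to at most $32$ pairs, in either direction. By Lemma \ref{lem split}(b) and the Cauchy--Schwarz inequality, the replacement costs at most $C\rho^{-7}\rho^3\rho^2\caE$.

\emph{The terms $v_x$.} Again at most one summand of $F$ changes, so $\theta/\theta'\leq\rho^8$. Only those $x$ for which $B_x$ meets $I$ contribute, and there are at most $C\rho^{18}|I|$ of them. By Lemma \ref{lem split}(a) the contribution is at most $C\rho^{-22}(\rho^2\caE+\rho^{18}|I|y)$.

For large $\rho$ the total coefficient of $\caE$ is negative. Hence $y'\leq C\rho^{-4}|I|y$, and $y(\tau)\leq\e{|I|}$.
\end{proof}

\subsection{Contours and polymers}

Let $L'\leq M\leq3L'$. Let $O_1,O_2$ be operators of norm at most one. Suppose that the support of $O_i$, together with its neighboring sites, lies in a nonempty connected set $Y_i$ of blocks. Let $Z_M(s_1,s_2)$ be the trace of a product of $M$ factors $\e{-\tau(K+V)}$, with $1+s_iO_i$ inserted after step $t_i$. We assume that $|s_i|\leq(\varepsilon/2)^{|Y_i|}$.

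We absorb an insertion by replacing $T(I)$, at the relevant step, by
\[
T(I)+s_i\sum_{I_0:\,I_0\cup Y_i=I}O_iT(I_0).
\]
This preserves the form \eqref{product}, changes nothing unless $Y_i\subset I$, and at most doubles the bound on the norm. After both insertions, the operators $T_t(I)$ of step $t$ have norm at most $(4\varepsilon)^{|I|}$. We obtain
\[
Z_M=\sum_\omega\caZ(\omega),\qquad\caZ(\omega)=\Tr T_M(I_M)\cdots T_1(I_1).
\]
A configuration $\omega=(I_1,\dots,I_M)$ is a subset of the space-time torus $\bbZ_{L'}^2\times\bbZ_M$. The rank of $P^I$ is at most $4d^{|I|}$, where $d$ depends on $r,p,n$ only, and some step has $|I_t|\leq|\omega|/M$. Once $L$ is so large that $d^{1/M}\leq2$, we have
\begin{equation}\label{weight}
|\caZ(\omega)|\leq4(8\varepsilon)^{|\omega|}.
\end{equation}

We call \emph{contours} the connected components of $\omega$. The weight does not factorize over contours, because the two kinds of toric code excitations pick up a sign when their world lines link. We therefore call two contours \emph{close} if
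\[
\dist(\gamma,\gamma')\leq3\min\{|\gamma|,|\gamma'|\}.
\]
A \emph{polymer} is a configuration whose contours form a connected graph for this relation. Two polymers are \emph{compatible} if no contour of one is close to a contour of the other. Configurations are in bijection with families of compatible polymers.

In a rooted spanning tree of a polymer, each contour $\gamma$ can be joined to its parent by a path of length at most $3|\gamma|$. A polymer of size $k$ is thus contained in a connected set of size at most $4k$, and at most $C^k$ such polymers contain a given point. A contour or polymer is \emph{small} if its size is at most $L'/100$, and \emph{large} otherwise.

\begin{lemma}\label{lem factor}
Let $\omega_*$ be the union of the large polymers of $\omega$. Then
\[
\caZ(\omega)=\caZ(\omega_*)\prod_\Gamma\tfrac14\caZ(\Gamma),
\]
where the product runs over the small polymers of $\omega$.
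\end{lemma}

\begin{proof}
Choose an orthonormal basis of each auxiliary space that starts with the vacuum, and introduce the corresponding clock and shift matrices. A \emph{monomial} is a product of these and of Pauli matrices. Any two monomials commute up to a phase. The \emph{checks} are the clock matrices and the $\Sigma_x^1,\Sigma_x^3$, and a \emph{syndrome} is a list of their joint eigenvalues. Each monomial changes the syndrome in a fixed way.

Expand every $T_\frc$ in monomials, and sum over syndromes between consecutive steps. In a nonzero term, the syndrome between steps $t$ and $t+1$ is trivial outside $I_t\cap I_{t+1}$. Different components of $I_t$ affect disjoint sets of checks. The terms are therefore labeled by independent choices, one for each contour, of its monomials and of a consistent sequence of syndromes on it. The coefficients factorize. It remains to factorize the trace for each such choice.

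Let $\gamma$ be a small contour. Commute all its monomials to the beginning of the time interval that it occupies. This produces one phase for each other contour. The product of the monomials of $\gamma$ does not change the syndrome. It is thus a phase times a product of checks, located within two blocks of the spatial bounding rectangle of $\gamma$. These checks can be replaced by their values in the syndrome at that time, which again produces one phase for each other contour.

The trace is therefore equal to the trace without $\gamma$, multiplied by $\varphi(\gamma)\prod_{\gamma'\neq\gamma}\varphi(\gamma,\gamma')$. Each phase depends only on the indicated contours and on the choices made for them. If $\dist(\gamma,\gamma')>3|\gamma|$, then $\gamma'$ is at distance at least $4$ from the bounding box of $\gamma$, and $\varphi(\gamma,\gamma')=1$.

Remove the small contours one at a time, in a fixed order of nondecreasing size. Only phases $\varphi(\gamma,\gamma')$ with $|\gamma|\leq|\gamma'|$ occur, and they equal $1$ unless the two contours belong to the same polymer. Apply the same procedure to $\omega_*$ and to each small polymer separately, and compare the results. Since $\Tr P=4$, the claim follows.
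\end{proof}

We recall the theorem of Koteck\'y and Preiss \cite{KP}. Write $\nsim$ for incompatibility, and suppose that complex weights satisfy $\sum_{\Gamma'\nsim\Gamma}|z(\Gamma')|\e{2|\Gamma'|}\leq|\Gamma|$ for all $\Gamma$. Then the partition function of any set of polymers equals $\exp\sum_\caC\Phi(\caC)$, where the sum runs over the clusters of that set, that is, its $\nsim$-connected subsets. The term $\Phi(\caC)$ is an analytic function of the weights of the polymers in $\caC$, and
\begin{equation}\label{kp}
\sum_{\caC\nsim\Gamma}|\Phi(\caC)|\e{\|\caC\|}\leq|\Gamma|,\qquad\|\caC\|=\sum_{\Gamma'\in\caC}|\Gamma'| .
\end{equation}

We take $z(\Gamma)=\frac14\caZ(\Gamma)$ for small polymers and $z(\Gamma)=0$ for large ones. By \eqref{weight}, the sum in the hypothesis is at most $|\Gamma|\sum_{k\geq1}(6k+1)^3(C\varepsilon)^k$. We now fix $r$ so large that this is at most $|\Gamma|$ and that all earlier requirements hold. From here on $c$ and $C$ may depend on $r$; in particular $cL\leq L'\leq L$. By the spanning tree argument, a cluster has diameter at most $4\|\caC\|$.

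\begin{proposition}\label{prop cluster}
Uniformly in $M,s_1,s_2$ as above,
\[
Z_M(s_1,s_2)=4\exp\Bigl(\sum_\caC\Phi(\caC)\Bigr)\bigl(1+O(\e{-cL})\bigr).
\]
\end{proposition}

\begin{proof}
Use Lemma \ref{lem factor} and sum over the small polymers for fixed $\omega_*$. The main term comes from $\omega_*=\emptyset$. For other $\omega_*$ we must omit the clusters incompatible with $\omega_*$, and by \eqref{kp} this changes the exponent by at most $|\omega_*|$. By \eqref{weight} the relative error is at most $\exp\bigl(\sum_{\Gamma\text{ large}}(8{\rm e}\varepsilon)^{|\Gamma|}\bigr)-1$, which is $O(\e{-cL})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gap}]
Take $s_1=s_2=0$. By \eqref{kp}, the clusters with $\|\caC\|>L'/100$ contribute $O(\e{-cL})$. The weights of the other clusters do not depend on $M$ and are invariant under time translations. Since $Z_M>0$, there is a real number $f$, independent of $M$, such that $Z_M=4\e{-Mf}(1+O(\e{-cL}))$.

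Let $x_i$ be the eigenvalues of $\varrho=\exp\bigl(L'f-L'\tau(K+V)\bigr)$. Taking $M=L',2L',3L'$ gives $\sum_ix_i^j=4+O(\e{-cL})$ for $j=1,2,3$. Therefore
\[
\sum_ix_i(1-x_i)^2=O(\e{-cL}).
\]
The eigenvalues below $\frac12$ thus add up to $O(\e{-cL})$. The others are $1+O(\e{-cL/2})$, so there are exactly four of them. It follows that $H'$ has four lowest eigenvalues with exponentially small splitting, and a gap of at least $c$ above them. If $\bfP'$ is their spectral projection, then after decreasing $c$,
\begin{equation}\label{tracenorm}
\|\varrho-\bfP'\|_1\leq C\e{-cL}.
\end{equation}

It remains to check that these four states are physical. We have $\Tr\bfP'(K+V)\leq\Tr P(K+V)=0$, while $K+V\geq G/8\rho-\rho^{-30}L^2$ by Lemma \ref{lem split}. Since $\bfP'$ is invariant under even translations, $\Tr\bfP'g_x\leq1$ for every $x$. By \eqref{Ug}, the spectral projection $\hat\bfP=\caU\bfP'\caU^\dagger$ of $\hat H$ satisfies $\Tr\hat\bfP g_x\leq C$.

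Lemma \ref{lem compare} now gives $\Tr\hat\bfP1_{b\text{ bad}}\leq C/p<1$. The two projections commute, so this trace is an integer, and it vanishes. Hence the range of $\hat\bfP$ lies in $\caK$. On $\caK$, the operator $Um_bU^\dagger$ commutes with $\hat H$ and has nonnegative integer spectrum. By \eqref{rem} and $N_x\leq pg_x/n$, we have $\Tr\hat\bfP Um_bU^\dagger\leq C_p/n<1$, so this trace vanishes too. Thus $U^\dagger$ maps the four states into $\caH_L$. Up to a constant, $H_L$ is unitarily equivalent to the restriction of $p\hat H$ to the invariant subspace $U\caH_L$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm topo}]
Extend an operator $O$ of the spin system by zero to other particle numbers on its support. Conjugate it by $U$, extend it as in Section \ref{sec dimer}, and conjugate it by $\caU^\dagger$. These steps do not increase the norm, and they preserve products and matrix elements on the physical subspace. They enlarge the support by less than $\rho$. We may therefore work with $\bfP'$, and choose the set of blocks $Y$ with $|Y|\leq9|O|$.

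A cluster weight depends on $s_i$ only if the cluster contains $Y_i\times\{t_i\}$. Let $D$ be the space-time distance between these two sets. By Proposition \ref{prop cluster}, \eqref{kp} and Cauchy's estimate,
\[
\bigl|\partial_{s_1}\partial_{s_2}\log Z_M(0,0)\bigr|\leq(2/\varepsilon)^{|Y_1|+|Y_2|}\bigl(\e{-D/4}+C\e{-cL}\bigr).
\]
Take $M=L'$ and $t_1=t_2$. By \eqref{tracenorm}, the derivative equals $\langle O_1O_2\rangle-\langle O_1\rangle\langle O_2\rangle$ up to $O(\e{-cL})$. This proves (b).

Next take $M=2L'$, $t_2-t_1=L'$, $O_1=O^\dagger$ and $O_2=O$, so that $D\geq L'$. Up to the same error, the derivative equals
\[
\tfrac14\Tr(\bfP O^\dagger\bfP O)-|\langle O\rangle|^2=\tfrac14\|\bfP O\bfP-\langle O\rangle\bfP\|_2^2 .
\]
This proves (a).
\end{proof}

\section{Discussion}

We have shown that the phase diagram of the nearest-neighbor $Sp(N)$ antiferromagnet on the triangular lattice contains a gapped liquid with the fourfold topological degeneracy of the toric code, for both parities of $p$. The $Sp(N)$ symmetry is not needed for its stability. The estimates \eqref{H1} and \eqref{H2} hold with room to spare, so both theorems persist under any translation-invariant nearest-neighbor perturbation whose terms have norm at most $cp$.

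Our result does not cover the whole region in which the liquid is expected. The saddle-point analysis of \cite{Sac} takes $N\to\infty$ at fixed $p/N$, whereas we take $N$ large at fixed $p$, and we have not estimated $p_0$ or $N_0(p)$. At fixed $p/N$ a positive fraction of the singlets are longer than one edge, and they would have to be included in the background. Nothing is claimed for small $p$, where the dimer model \eqref{qdm} has no small parameter and may well crystallize.

The kagome lattice, which is also treated in \cite{Sac}, has no $4$-cycles. Its dimers resonate only at a higher order in $1/N$, so a different background is needed. Section \ref{sec contour} may still be useful there, since its spectral estimates depend on the model only through \eqref{H1} and \eqref{H2}.

\end{document}
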